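\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\def\Z{{\mathbb Z}}
\def\Xs{{\mathbb X}}
\def\Os{{\mathbb O}}
\def\Sy{{\mathfrak S}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\hF{{\widehat{\mathcal F}}}
\def\kk{{\mathbf k}}
\def\x{{\mathbf x}}
\def\HFK{\widehat{\operatorname{HFK}}}
\def\HFKm{\operatorname{HFK}^-}
\def\Ind{\operatorname{Ind}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\ce}[1]{\lceil #1\rceil}

\begin{document}

\title[Knot Floer Homotopy Type]
{An Invariant Stable Homotopy Type\\ for Knot Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We associate with a rectangular diagram of a knot an explicit filtered
CW spectrum whose homology is knot Floer homology, and prove that its filtered
stable homotopy type is a knot invariant. Every nonzero Steenrod operation
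acts nontrivially for some knot.
\end{abstract}

\maketitle

\section*{Introduction}

Knot Floer homology, due to Ozsv\'ath--Szab\'o \cite{OS1} and Rasmussen
\cite{Ra}, assigns to a knot $K\subset S^3$ abelian groups $\HFK_d(K,k)$ and
$\HFKm_d(K,k)$, indexed by the Maslov grading $d$ and the Alexander grading $k$.
The complex defining $\HFKm$ has an endomorphism $U$ of bidegree $(-2,-1)$,
whose cone computes $\HFK$. The latter groups categorify the Alexander
polynomial and satisfy
\begin{equation}\label{sym}
\HFK_d(K,k)\cong\HFK_{d-2k}(K,-k).
\end{equation}

Cohen, Jones and Segal \cite{CJS} proposed to realize Floer complexes as
cellular chain complexes of spectra. For Khovanov homology such a refinement
was found by Lipshitz and Sarkar. They built a spectrum from a knot diagram,
proved its invariance \cite{LS1}, and showed that its Steenrod square
$\operatorname{Sq}^2$ can be nonzero \cite{LS2}.

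The same problem for knot Floer homology has been approached through the
toroidal grid complex of \cite{MOS}, \cite{MOST}. Sarkar \cite{Sa1} proved that
the intervals of the underlying poset are shellable and obtained a flow
category. Manolescu and Sarkar \cite{MS} constructed a framed flow category by
obstruction theory, and hence a spectrum for each grid diagram. They left its
invariance as a conjecture. As far as we know, invariance has not been
proved for this or any other spectrum built from a knot Floer complex, and no
example with a nonzero $\operatorname{Sq}^2$ has been given.

In this paper we construct such a spectrum, prove its invariance, and give
the examples. We use Beliakova's idea \cite{Be} of replacing the torus by a
genus zero Heegaard diagram, made of long ovals around the rows and columns,
and of cancelling its bigons. Our starting observation is that the positive
domains of this diagram form a product of the Bruhat order with copies of $\Z$.
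The cells and attaching maps can therefore be written down directly.

\subsection*{Main results}
A rectangular diagram $D$ of complexity $n\geq 2$ is an $n\times n$ grid with
one $X$ and one $O$ in each row and in each column, no two in the same square.
We number columns from the left and rows from the bottom. We call $D$
{\em pointed} if its top right square contains an $X$, denoted by $X_*$.
This can be achieved by cyclic permutations. The first $m=n-1$ rows and columns
are called {\em inner}, and the last ones {\em outer}. Let $\Xs$ be the set of
the $X$'s other than $X_*$, and $\Os$ the set of all $O$'s. Their elements are
called {\em basepoints}.

For a permutation $w\in\Sy_m$ and $0\leq a,b\leq m$, put
$$r_w(a,b)=\#\{c\leq a \mid w(c)\leq b\}.$$
We write $u\leq w$ if $r_u\leq r_w$. This is the opposite of the usual Bruhat
order, and is isomorphic to it \cite[Chapter 2]{BB}. We give
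$\Sy_m\times\Z^m\times\Z^m$ the product order. The {\em weight} of a basepoint
$p$ in column $i$ and row $j$ is the function
\begin{equation}\label{weight}
\mu_p(w,s,t)=r_w(i-1+\bar s_i,\;j-1+\bar t_j)+\fl{s_i/2}+\fl{t_j/2},
\end{equation}
where the bar denotes the residue in $\{0,1\}$ modulo 2, and $s_n=t_n=0$.
For $\kk\in\Z^{\Os}$ we set $|\kk|=\sum k_O$ and
\begin{equation}\label{set}
S(D,\kk)=\{\,\mu_X=0 \text{ for all } X\in\Xs,\quad
\mu_O\leq k_O \text{ for all } O\in\Os\,\}.
\end{equation}
In Section 1 we define a finite CW spectrum $\E(D,\kk)$ with one cell for each
element of this set. Increasing $\kk$ gives inclusions of subspectra.
Two diagrams of spectra are {\em naturally equivalent} if they are connected
by a zigzag of natural transformations which are stable equivalences.
All homology groups have integer coefficients.

\begin{Thm}\label{main}
Let $D$ be a pointed diagram of an oriented knot $K$. There are a sequence of
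spectra $\cdots\to\F_{k-1}\to\F_k\to\cdots$, integers $c,c'$, and a natural
equivalence $\E(D,\kk)\simeq\Sigma^{c'}\F_{|\kk|+c}$ with the following
properties.
\begin{itemize}
\item[(a)] If $\hF_k$ is the cofibre of $\F_{k-1}\to\F_k$, then
$$H_d(\F_k)\cong\HFKm_{d-2k}(K,-k),\qquad H_d(\hF_k)\cong\HFK_d(K,k).$$
The maps of the sequence induce $U$. The spectrum $\F_k$ is contractible for
$k\ll0$ and is the sphere spectrum for $k\gg0$.
\item[(b)] Up to natural equivalence, the sequence depends only on $K$.
\end{itemize}
\end{Thm}

Thus the Steenrod algebra acts on knot Floer cohomology, and the action is a
knot invariant. The next theorem shows that these spectra can be
arbitrarily complicated.

\begin{Thm}\label{univ}
For every finite simplicial complex $Y$ there is a knot $K$ such that the
suspension spectrum of $Y$ is a wedge summand of a finite wedge of shifted
copies of the spectra $\hF_k(K)$. Consequently, every nonzero element of the
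mod $p$ Steenrod algebra acts nontrivially on the cohomology of some
$\hF_k(K)$, and $\hF_k(K)$ is not always a wedge of Moore spectra.
\end{Thm}

We do not compare our spectra with those of \cite{MS}, so the conjecture made
there about that particular construction is not decided here. We treat only
knots, and only domains which avoid the $X$'s.

Section 1 contains the construction and computes the homology.
Theorem \ref{main} is proved in Section 2. As in \cite{LS1}, the equivalences
come from discarding acyclic subcomplexes and quotient complexes.
In Section 3 we compute examples and prove Theorem \ref{univ}.

\section{The spectrum $\E(D,\kk)$}

\subsection{Cells}
Write $\Delta(P)$ for the order complex of a poset $P$. By a theorem of
Bj\"orner and Wachs \cite{BW}, \cite[Theorem 2.7.7]{BB}, the order complex of an
open Bruhat interval of length $\ell$ is a sphere of dimension $\ell-2$.
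We use the resulting cell complex \cite{Bj} in the following form.

Let $I\subset\Sy_m$ be a closed interval with minimum $z$, and let $|w|$ be the
rank of $w$ in $I$. Let $E(I)$ be the space of functions
$\lambda\colon I\setminus\{z\}\to[0,\infty)$ whose support is a chain. Let $c_w$
consist of the functions whose support has largest element $w$, and put
$c_z=\{0\}$. The one--point compactification of $E(I)$ is
$\Delta(I)/\Delta(I\setminus\{z\})$, and $c_w$ is the interior of the ball
$\Delta([z,w])$. So $c_w$ is an open cell of dimension $|w|$. Its closure in
$E(I)$ is the union of the $c_u$ with $u\leq w$, and every covering relation has
incidence number $\pm1$.

Similarly, the space of finitely supported sequences $(\lambda_i)_{i>-N}$ in
$[0,\infty)$ is divided into cells according to the support. For an integer
$s\geq-N$, let $c_s$ be the cell with support $\{i\mid -N<i\leq s\}$.

A subset $S$ of a poset is {\em convex} if it contains every element lying
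between two of its elements. We call $S\subset I\times\Z^l$ {\em thin} if it is
convex and two comparable elements of $S$ differ by at most 1 in each
$\Z$--coordinate. For finite thin $S$ and large $N$, consider
$$\bigcup_{(w,s)\in S}c_w\times c_{s_1}\times\dots\times c_{s_l}.$$
No cell lies strictly between $c_s$ and $c_{s+1}$. Hence these cells form a
convex set in the face poset of the product, their union is locally closed, and
its one--point compactification is a CW complex. Increasing $N$ by one suspends
this complex $l$ times. We let $|S|$ be its $lN$--fold formal desuspension.
An infinite thin set is the union of its finite lower subsets, and we let $|S|$
be the union of their CW spectra.

The cell of $(w,s)$ in $|S|$ has dimension $|w|+\sum s_i$. The cellular
differential is the sum over covering relations, with signs. Shifting a
coordinate suspends $|S|$. A lower subset $S'\subset S$ gives a subspectrum,
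with quotient $|S\setminus S'|$.

\subsection{Cancellation}
We call $S$ {\em acyclic} if $|S|$ has zero homology. In all sets used below
the dimensions of the cells are bounded. By Whitehead's theorem, discarding an
acyclic lower or upper subset is then a stable equivalence.

\begin{lem}\label{cancel}
Let $\pi$ be an order preserving map from a thin set $S$ to a poset without
infinite descending chains. If all fibres of $\pi$ are acyclic, so is $S$.
\end{lem}

\begin{proof}
Given a cycle, choose a maximal fibre among those meeting its support. The part
of the cycle in this fibre is a boundary there. Subtracting a boundary in $S$
replaces it by terms in finitely many lower fibres. This process terminates.
\end{proof}

The typical acyclic fibre is a pair of elements, one covering the other.

\begin{lem}\label{interval}
Let $J\subset I$ be a closed interval with minimum $z'$, and let
$S\subset J\times\Z^l$ be thin. The spectrum $|S|$ formed in $I$ is equivalent
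to the $|z'|$--fold suspension of the one formed in $J$. The equivalence
commutes with inclusions of lower subsets.
\end{lem}

\begin{proof}
We may assume $z'\neq z$. In the union of the cells $c_w$ with $w\in J$, the
condition $\lambda(z')>0$ defines an open subset equal to $c_{z'}\times E(J)$.
Collapsing its complement has degree $\pm1$ on every cell.
\end{proof}

\subsection{Definition of $\E(D,\kk)$}
For integers $a\leq b\leq a+1$ put
$$[a,b]_{2i}=a+i,\qquad [a,b]_{2i+1}=b+i.$$
This is nondecreasing in $a$, in $b$ and in the index. The weight
\eqref{weight} has this form in $s_i$, and also in $t_j$. So it is order
preserving.

More generally, a {\em system of weights} is a family of order preserving
functions $\nu_p\colon\Sy_m\times\Z^{2m}\to\Z$, where $\nu_p$ depends only on
$w$ and on the coordinates $s_i,t_j$ of the column and row of $p$, and
increases by 1 when one of these increases by 2. Define $S(\nu,\kk)$ as in
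\eqref{set}. This set is convex. It is thin, because each inner row and column
contains an element of $\Xs$.

It is also finite. Indeed, $\nu_p-(s_i+t_j)/2$ is bounded. Following the knot
from the $O$ in the outer column, we find successively that every $t_j$ is
bounded above and every $s_i$ below. Starting from the $O$ in the outer row
gives the opposite bounds. We define
$$\E(D,\kk)=|S(D,\kk)|.$$

We write $\approx$ for natural equivalence up to a suspension and a translation
of $\kk$. Adding constants to the weights preserves the $\approx$--class,
since a constant added to $\nu_X$ can be removed by shifting the coordinate of
its column.

\begin{lem}\label{compare}
Let $\nu\geq\nu'$ be families of order preserving functions defining thin sets
$S=S(\nu,\kk)$ and $S'=S(\nu',\kk)$. If $S\setminus S'$ and $S'\setminus S$ are
acyclic for all $\kk$, then $|S|$ and $|S'|$ are naturally equivalent.
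\end{lem}

\begin{proof}
Let $\xi\in S\cap S'$. If $\xi\leq\eta\in S$, then
$\nu'(\xi)\leq\nu'(\eta)\leq\nu(\eta)$, so $\eta\in S'$. Thus $S\cap S'$ is an
upper subset of $S$. In the same way it is a lower subset of $S'$. We get
equivalences $|S|\to|S\cap S'|\to|S'|$. They are natural, since a cell of $S$
survives exactly when all $\nu'_X$ vanish on it, whatever $\kk$ is.
\end{proof}

\subsection{Homology}

\begin{pro}\label{hom}
There are integers $c,c'$ such that, with $k=|\kk|+c$,
$$H_{d+c'}(\E(D,\kk))\cong\HFKm_{d-2k}(K,-k).$$
Increasing one coordinate of $\kk$ by 1 induces $U$.
\end{pro}

\begin{proof}
Draw long ovals around the inner rows and columns, as in \cite{Be}. This is a
multi--pointed Heegaard diagram for $K$ on $S^2$. The outside region contains
$X_*$, and all other regions are bigons or rectangles. An element $\xi=(w,s,t)$
determines a generator $\x$, whose $i$--th point lies on the $i$--th vertical
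and the $w(i)$--th horizontal oval. The point is on the left side of the former
if $s_i$ is odd, and on the right side otherwise. It is on the lower side of the
latter if $t_{w(i)}$ is odd, and on the upper side otherwise.

The first term of \eqref{weight} counts the points of $\x$ southwest of $p$.
So $\mu_p$ makes sense for any point $p$ off the ovals, if we keep only the
terms $\fl{s_i/2}$, $\fl{t_j/2}$ of the ovals enclosing $p$. For two elements
$\xi,\eta$, the function $p\mapsto\mu_p(\xi)-\mu_p(\eta)$ is a domain connecting
their generators and avoiding $X_*$. Two such domains with the same corners
differ by discs bounded by the ovals. Hence, for fixed $\xi$, every domain from
$\x$ avoiding $X_*$ comes from a unique $\eta$.

The multiplicities between the ovals and in their end caps show that the domain
is nonnegative exactly when $\xi\geq\eta$. Covering relations give the empty
rectangles and the bigons. These are therefore all the nonnegative domains of
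index one, and each counts with a sign $\pm1$ \cite{SW}.

Consider the Floer complex over $\Z[U_O\mid O\in\Os]$ which counts the domains
avoiding all $X$'s. It computes $\HFKm(K)$, and each $U_O$ acts as $U$;
see \cite{OS2}, \cite{MOS}, and \cite{Sa2} for orientations. Send
$\xi\in S(D,\kk)$ to $\prod U_O^{k_O-\mu_O(\xi)}\x$. The elements over $\x$ on
which all $\mu_X$ vanish differ by the translations $s_i\mapsto s_i+2$,
$t_j\mapsto t_j-2$, one for each $X\in\Xs$ in position $(i,j)$. Since $K$ is a
knot, their effects on $(\mu_O)$ form a basis of the lattice of vectors with sum
zero. Moreover, $\sum\mu_O(\xi)$ is a constant minus the Alexander grading of
$\x$. So $S(D,\kk)$ is in bijection with the monomial basis of the Floer complex
in one Alexander grading $-|\kk|-c$. The gradings and the maps $U_O$ are as
stated, and the differentials agree up to signs.

It remains to compare the signs (compare \cite{MOST}, \cite{Dr}). Both the
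cellular and the holomorphic signs are defined on all covering relations of
$\Sy_m\times\Z^{2m}$. Both anticommute on each interval of length two with two
middle elements. For the holomorphic signs this holds because the index two
domain connects distinct generators, so the two broken strips are the only ends
of its moduli space. Fill in these squares in the Hasse graph. Any two maximal
chains of a Bruhat interval are related by moves across squares, since the open
interval is a sphere. Hence the resulting 2--complex is simply connected for
$\Sy_m$, and so also for $\Sy_m\times\Z^{2m}$. The ratio of the two sign systems
is a cocycle on it. It is therefore removed by changing the signs of basis
elements, independently of $\kk$.
\end{proof}

\section{Moves that preserve the homotopy type}

We use the following {\em inner moves} on pointed diagrams, together with their
inverses and their analogues for rows.
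\begin{itemize}
\item {\em Exchange.} Interchange adjacent inner columns $P$ and $Q$, provided
no basepoint of $P$ lies in a row strictly between the two basepoints of $Q$.
The columns may have basepoints in a common row.
\item {\em Deletion.} Call an inner column {\em short} if its basepoints lie in
adjacent inner rows. Delete a short column and merge these two rows.
\end{itemize}
Our construction is symmetric under $w\mapsto w^{-1}$, $s\leftrightarrow t$.
So statements about columns also hold for rows.

\subsection{Exchange}

\begin{pro}\label{exchange}
If $D$ and $D'$ differ by an exchange, then $\E(D,\kk)\approx\E(D',\kk)$.
\end{pro}

\begin{proof}
Let $P$ and $Q$ be the columns $i$ and $i+1$ of $D$. In both diagrams, denote
the coordinate of $P$ by $u$ and that of $Q$ by $v$. For a basepoint of these
columns in row $j$, let $h_-,h_0,h_+$ be the functions
$$r_w(a,j-1+\bar t_j)+\fl{t_j/2},\qquad a=i-1,\ i,\ i+1.$$
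They are order preserving, and $h_0-h_-$, $h_+-h_0\in\{0,1\}$. Put
$$f=\min(h_+,h_-+1),\qquad g=\max(h_-,h_+-1).$$
Then $g\leq h_0\leq f$. Each basepoint of $P$ is either {\em low}, that is, not
above either basepoint of $Q$, or {\em high}, that is, not below either of them.
In $D'$, subtract 1 from the weights of the high basepoints and shift $v$ by
one. The weights of $D$ and $D'$ are then the outer rows of the following table.
Its middle row defines a third system $\nu$.
$$
\begin{array}{c|ccc}
 & p\in P\text{ low} & p\in P\text{ high} & q\in Q\\ \hline
D & [h_-,h_0]_u & [h_-,h_0]_u & [h_0,h_+]_v\\
\nu & [h_-,f]_u & [h_-,g]_u & [h_0,f]_v\\
D' & [h_0,h_+]_u & [h_0-1,h_+-1]_u & [h_0,h_-+1]_v
\end{array}
$$
The other weights are the same in the three systems, and do not involve
$r_w(i,\cdot)$. Each entry of an outer row is everywhere at least, or everywhere
at most, the middle entry. We pass from either outer row to $\nu$ by
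Lemma \ref{compare}.

{\em Step 1: the weights of $P$, one at a time.} Fix $w$ and all coordinates
except $v$. The two weights of $Q$ have the form $[a,b]_v$. If $b-a$ is the same
for both, the values of $v$ split into consecutive pairs on which all weights
are constant. These are the pairs joined by a bigon without basepoints.

Otherwise the point of the generator on the oval of $Q$ lies between the two
basepoints of $Q$. It is then above the low basepoints and below the high ones.
For $D$, this gives $h_+=h_0$ at a low basepoint and $h_+=h_0+1$ at a high one.
For $D'$, it gives $h_0=h_-$ and $h_0=h_-+1$, respectively. In all four cases the
old weight equals the new one. So the two difference sets consist of bigon
pairs, and are acyclic by Lemma \ref{cancel}.

{\em Step 2: the weights of $Q$.} The old and new weights agree for even $v$.
For odd $v$, no weight in either system involves $r_w(i,\cdot)$. Hence the
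difference sets are unions of pairs obtained by interchanging $w(i)$ and
$w(i+1)$. Each pair is a covering relation, and is a fibre of the order
preserving map which forgets $r_w(i,\cdot)$. Lemma \ref{cancel} applies again.
\end{proof}

\subsection{Deletion}

\begin{pro}\label{deletion}
Let $D$ be obtained from $D'$ by deleting a short column with basepoints $X$ and
$O_1$. Let $O_2$ be the $O$ in the row of $X$. Then
$$\E(D';k_1,k_2,k_3,\dots)\approx\E(D;k_1+k_2,k_3,\dots)$$
as diagrams in all the variables $k_i=k_{O_i}$.
\end{pro}

\begin{proof}
Let $D$ have $m$ inner columns. The short column can be exchanged with any inner
column. Its two rows can be exchanged as well, since they have basepoints in a
common column. These moves do not change $D$. So we may assume that the short
column is column $m+1$, that row $j$ contains $X$ and $O_2$, and that row $j+1$
contains $O_1$ and another basepoint $X'$. Write $v=s_{m+1}$, $t'=t_j$ and
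$t=t_{j+1}$.

{\em Step 1: shortening the oval.} The function $w(m+1)$ is order preserving.
The elements with $w(m+1)<j$ form a lower subset, and those with $w(m+1)>j+1$ an
upper subset. Both consist of bigon pairs in $v$, and we discard them.

Write $w(m+1)=j+e$ with $e\in\{0,1\}$, and let $\bar w\in\Sy_m$ record the
relative order of $w(1),\dots,w(m)$. For $a\leq m$, the number $r_w(a,b)$ equals
$r_{\bar w}(a,b)$ if $b<j+e$, and $r_{\bar w}(a,b-1)$ otherwise. So the remaining
permutations form an interval isomorphic to $\Sy_m\times\{0,1\}$.
By Lemma \ref{interval} we may work in this interval. Up to constants,
\eqref{weight} gives
$$
\begin{array}{c|cc}
 & \mu_X & \mu_{O_1}\\ \hline
e=0 & \fl{(v+t')/2} & \ce{v/2}+\ce{t/2}\\
e=1 & \fl{v/2}+\ce{t'/2} & 1+\fl{(v+t)/2}
\end{array}
$$
For $p\in\{O_2,X'\}$, let $\rho_p(\tau)$ be the weight of $p$ in $D$, evaluated
at $\bar w$, with coordinate $\tau$ for the merged row. Then
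\begin{align}
\mu_{O_2}&=\rho_{O_2}(t') &&\text{unless $e=0$ and $t'$ is odd,}\label{two}\\
\mu_{X'}&\geq\rho_{X'}(t) &&\text{with equality unless $e=1$ and $t$ is even.}
\label{prime}
\end{align}
All other weights agree with those of $D$ up to constants.

Let $\Phi$ be the set of triples $(e,v,t')$ with $\mu_X=0$, and let
$\Phi(t,k_1)$ be its subset where $\mu_{O_1}\leq k_1$. For each $(e,t')$, the set
$\Phi$ has two elements, with consecutive values of $v$. Put $\tau=t-2k_1$.
By the table, $\Phi(t,k_1)$ contains both or neither of them, except when
\begin{equation}\label{single}
(e,t')=\begin{cases}(0,\tau) & \text{for even } t,\\
(1,\tau),\ (0,\tau+1)\text{ or }(1,\tau+1) & \text{for odd } t.\end{cases}
\end{equation}
The two single elements with $t'=\tau+1$ both have $v=-\tau-1$, so one covers
the other.

{\em Step 2: the weight of $X'$.} Replace $\mu_{X'}$ by $\rho_{X'}(t)$.
By \eqref{prime} and \eqref{single}, the difference sets consist of pairs in $v$,
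so Lemma \ref{compare} applies. Call the resulting set $S_1$.

{\em Step 3: the weight of $O_2$.} Define $S_2$ by replacing the condition
$\mu_{O_2}\leq k_2$ in $S_1$ by $\rho_{O_2}(t)\leq k_1+k_2$, that is, by
$\rho_{O_2}(\tau)\leq k_2$. Let $S=S(D;k_1+k_2,k_3,\dots)$, with $t$ as the
coordinate of the merged row. Then $S_2$ is the subset of $S\times\Phi$ whose
fibres over $S$ are the sets $\Phi(t,k_1)$.

The set $S_1\cap S_2$ is a lower subset of both $S_1$ and $S_2$, and all three
increase with $\kk$. Consider the single elements \eqref{single}. For those with
$t'=\tau$ the two conditions coincide by \eqref{two}, so they are not in a
difference set. The two with $t'=\tau+1$ have the same $\mu_{O_2}$, again by
\eqref{two}, so a difference set contains both or neither. Thus the map
forgetting $(e,v)$ has acyclic fibres on each difference set. The sets $S_1$ and
$S$ are finite, and $t'$ is bounded below on $\Phi(t,k_1)$. So
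Lemma \ref{cancel} applies, and $|S_1|$, $|S_2|$ are naturally equivalent.

{\em Step 4: removing $\Phi$.} The part $e=0$ of $\Phi$ is given by
$v+t'\in\{0,1\}$. It is the face poset of a line. It meets $\Phi(t,k_1)$ in a
closed half--line, given by an upper bound on $v$. The part $e=1$ of $\Phi$ is a
disjoint union of mutually incomparable squares
$v\in\{-2a,1-2a\}$, $t'\in\{2a-1,2a\}$. These are acyclic, and each meets
$\Phi(t,k_1)$ in a union of pairs in $t'$. Hence the inclusions of $\Phi(t,k_1)$
and of the vertex $(0,0,0)$ into $\Phi$ are isomorphisms on homology. By
Lemma \ref{cancel}, applied to the projection onto $S$, the natural inclusions
$$|S_2|\longrightarrow|S\times\Phi|\longleftarrow|S\times\{(0,0,0)\}|=|S|$$
are equivalences.
\end{proof}

\subsection{Pointed diagrams}
By the theorem of Cromwell and Dynnikov \cite{Cr}, \cite{Dy}, two toroidal grid
diagrams of the same oriented knot are related by commutations and by
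(de)stabilizations at an $X$; see \cite[Chapter 3]{OSS}. A commutation
interchanges two adjacent columns whose markings lie in four distinct rows and
do not interleave, or does the same for rows. A pointed diagram is a toroidal
diagram with a chosen $X$.

\begin{lem}\label{moves}
Any two pointed diagrams of $K$ are related by inner moves.
\end{lem}

\begin{proof}
A commutation of two inner columns is an exchange. A commutation involving the
outer column moves the rightmost inner column $C$ to the far left, or
conversely. Let the basepoints of $C$ lie in rows $a<b$. These rows are inner,
and no row between them has a basepoint in the outer column. Split row $b$ in
two by inserting a short column at the far left, so that the lower new row joins
this column to $C$. This row spans all inner columns, so exchanges move it down
until it is adjacent to row $a$. Now $C$ is short, and we delete it. This
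realizes the commutation. Rows are treated in the same way.

Next we change the chosen $X$. Let $X_0$ and $X_1$ lie in the row and in the
column of some $O$ of a toroidal diagram $G$. Insert a column to the right of
this $O$ and a row above it. Replace the $O$ by a new $X_*$ in their common
square, with new $O$'s directly below and directly to the left of $X_*$. Call
this pointed diagram $D'$.

Commute the column of $X_*$ to the right along the torus until it is next to the
column $C$ of $X_0$. Then $C$ is the leftmost column, and the top inner row joins
$C$ to the outer column. Exchanges move this row down until $C$ is short.
Deleting $C$ gives $G$ pointed at $X_0$. By symmetry, $D'$ is also related to $G$
pointed at $X_1$. Since $K$ is connected, any two choices of $X$ are related.

Finally, a stabilization at an $X$ other than the chosen one is the inverse of a
deletion.
\end{proof}

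\subsection{Proof of Theorem \ref{main}}
Number the $O$'s along the knot so that $O_i$ and $O_{i+1}$ are joined through an
element of $\Xs$, for $1\leq i<n$. Stabilize $D$ at the $X$ between $O_1$ and
$O_2$. The new $O$ lies in a short column and in a short row, and deleting
either gives back $D$. If $k'$ is its variable, Proposition \ref{deletion} for
columns and for rows gives
$$\E(D;k_1+k',k_2,k_3,\dots)\approx\E(D;k_1,k'+k_2,k_3,\dots).$$
Fixing $k_1$, we see that $\E(D,\kk)$ depends on its first two variables only
through their sum, up to natural equivalence. Repeating this for $O_2,O_3$ and
so on, we obtain constants $c_i$ with
$$\E(D,\kk)\approx\E(D;c_1,\dots,c_{n-1},|\kk|).$$
This defines the sequence $\F$ up to suspension and translation, which we fix
using Proposition \ref{hom}. That proposition and \eqref{sym} give the homology
groups in (a). The group $\HFKm(K,-k)$ vanishes for $k\ll0$, and is $\Z$ in
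Maslov grading $-2k$ for $k\gg0$. This gives the rest of (a).

The sequence is recovered by restricting $\E(D,\kk)$ to any coordinate axis.
By Propositions \ref{exchange} and \ref{deletion} and Lemma \ref{moves}, its
$\approx$--class depends only on $K$. By (a), an equivalence between two such
sequences can involve neither a suspension nor a translation. This proves (b).
\qed

\section{Computations}

\subsection{The unknot}
For $n=2$ we have $\mu_X=\fl{(s+t)/2}$, and the weights of the two $O$'s are
$\ce{s/2}$ and $\ce{t/2}$. The set $\mu_X=0$ is the face poset of a line. The
conditions $s\leq2k_1$, $t\leq2k_2$ cut out a closed segment, which is nonempty
exactly when $k_1+k_2\geq0$. So $\F_k$ is the sphere spectrum for $k\geq0$, and
is trivial otherwise.

\subsection{Rank conditions}
We draw $w\in\Sy_N$ as the set of lattice points $(i,w(i))$. We regard
$r_w(a,b)$ as a number in the unit square with lower left corner $(a,b)$.
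For $x\in\Sy_N$ and a set $B$ of unit squares in $[1,N]^2$, put
$$\Gamma(x,B)=\{w\in\Sy_N\mid r_w=r_x\text{ on }B\}.$$

\begin{lem}\label{rank}
For every finite simplicial complex $Y$ there are $N$, $x$ and $B$ such that $x$
is the minimum of $\Gamma=\Gamma(x,B)$, and $\Delta(\Gamma\setminus\{x\})$ is
homotopy equivalent to an iterated suspension of $Y$.
\end{lem}

\begin{proof}
Let $\Ind G$ be the complex of independent sets of a graph $G$. We use two known
facts. By a theorem of Jonsson \cite[Theorem 3.7]{Ba}, there is a bipartite graph
$G$ with $\Ind G\simeq\Sigma Y$. By Csorba's theorem \cite{Cs}, in the form
\cite[Proposition 3.5]{PS}, if $H'$ is obtained from $H$ by contracting a path of
length three whose interior vertices have degree two, then
$\Ind H\simeq\Sigma\Ind H'$.

A {\em network} is a finite set of nodes in the plane, some pairs of which are
joined by horizontal or vertical edges. Edges contain no nodes in their
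interiors, but they may cross. Orient the edges eastwards and northwards. Two
edges {\em conflict} if one ends at the node where the other begins. Let $H$ be
the graph whose vertices are the edges of the network, and in which adjacency
means conflict.

Draw a horizontal line for each vertex in one part of $G$, and a vertical line
for each vertex in the other. For each edge of $G$, connect the two lines near
their crossing by a small link, made of one edge going north and two going east.
On each line, join consecutive ends of links by paths of three edges. Add one
edge before the first link on each horizontal line, and one after the last link
on each vertical line. A line without links carries a single edge. For this
network, contractions of paths of length three turn $H$ into $G$. So $\Ind H$
is an iterated suspension of $Y$, up to homotopy.

Add isolated nodes on several new lines between any two parallel lines through
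nodes. Order all $N$ nodes lexicographically, once with the abscissa first and
once with the ordinate first. Taking these two ranks as coordinates gives
$x\in\Sy_N$. Each edge becomes a strip of unit width, with its two nodes at the
southwest and northeast corners. Two strips share a square exactly when the
edges cross, begin at the same node, or end at the same node. Thanks to the
isolated nodes, the ends and crossings of a strip are separated by squares
belonging to this strip only. Let $B$ consist of the squares outside the strips.

Put $\delta=r_x-r_w$. The permutation matrix of $w$ is the mixed second
difference of $r_w$. Hence $\Gamma$ is in bijection with the integer functions
$\delta$, supported on the strips, which satisfy
\begin{equation}\label{local}
\delta_{NE}+\delta_{SW}-\delta_{NW}-\delta_{SE}\leq
\begin{cases}1&\text{at a node,}\\ 0&\text{at any other lattice point.}\end{cases}
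\end{equation}
The subscripts refer to the four adjacent squares. We solve these inequalities.

Applied to both sides of a strip, they say that $\delta$ is constant away from
the ends and crossings. At a crossing, let $\gamma$ be the value on the common
square, and let $a_N,a_E,a_S,a_W$ be the values on the four arms. Then
$$\max(a_N+a_W,\,a_S+a_E)\leq\gamma\leq\min(a_N+a_E,\,a_S+a_W).$$
So $a_N=a_S$, $a_E=a_W$ and $\gamma=a_N+a_E$. Thus each edge has a well defined
value. At a node, let $\gamma$ and $\gamma'$ be the values on the northeast and
southwest squares, and give missing arms the value 0. Then \eqref{local} says
$$\max(a_N,a_E)\leq\gamma\leq a_N+a_E,\quad
\max(a_S,a_W)\leq\gamma'\leq a_S+a_W,\quad \gamma+\gamma'\leq1.$$
So all edges have value 0 or 1, we have $\gamma=\max(a_N,a_E)$ and
$\gamma'=\max(a_S,a_W)$, and conflicting edges do not both have value 1.
Conversely, every independent set of $H$ gives a solution.

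Hence $\Gamma$ is opposite to the poset of independent sets of $H$, with $x$
corresponding to the empty set. Reversing the order of the rows reverses the
order on $\Sy_N$ and proves the lemma.
\end{proof}

\subsection{From rank conditions to knots}
Let $\widetilde S(D,\kk)\subset S(D,\kk)$ be the subset where $\mu_O=k_O$ for all
$O$. Its covering relations are the empty rectangles and the bigons containing
no basepoints.

\begin{lem}\label{knot}
For any $x$ and $B$ there are a pointed diagram $D$ of a knot and a vector $\kk$
such that $\widetilde S(D,\kk)$ contains a copy of $\Gamma(x,B)$ which is both a
lower and an upper subset, and on which $(s,t)$ is constant.
\end{lem}

\begin{proof}
We draw a closed curve made of horizontal and vertical segments. Its corners
will be the markings of $D$.

In the open northwest quadrant, draw $N$ vertical and $N$ horizontal {\em main}
segments, each vertical one crossing each horizontal one. Choose the following
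corners, in general position:
\begin{itemize}
\item the $4N$ ends of the main segments;
\item one corner in each square of $B$ in this lattice;
\item one corner just to the right of each vertical main segment, below all
horizontal ones;
\item one corner just above each horizontal main segment, to the right of all
vertical ones.
\end{itemize}
Here ``just'' means that no other abscissa, respectively ordinate, of a corner
lies in between. From each corner without a horizontal segment draw a ray to the
east, and from each corner without a vertical segment draw a ray to the south.
There are equally many rays of each kind, say $M$.

Let each southward ray turn east on the diagonal of the southwest quadrant. We
call these turning points {\em diagonal corners}. Let $y_1>\dots>y_M$ be the
heights of the eastward rays. Choose $y_0>y_1$ and $y_M>y_{M+1}>y_{M+2}>0$, and
add the corners
$$(c+1,y_c)\quad(0\leq c\leq M+2),\qquad
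(1,y_{M+1}),\qquad (2,y_{M+2}),\qquad X_*=(M+3,y_0).$$
Join corners lying on a common horizontal or vertical line. This gives $M$ arcs.
They have $M$ free ends going east from the diagonal corners, and $M$ going south
at the abscissas $3,\dots,M+2$. There are $N$ arcs with both ends of the first
kind, $N$ with both ends of the second kind, and the others have one of each.
So we can join ends of different kinds, by corners in the southeast quadrant, to
get a single closed curve. Orient it so that $X_*$ is an $X$. This is $D$.

For $w\in\Gamma(x,B)$, consider the generator consisting of
\begin{itemize}
\item the $N$ crossings of main segments given by $w$;
\item the $M$ diagonal corners;
\item the crossings $z_c=(c,y_c)$, $1\leq c\leq M+2$.
\end{itemize}
Each point is taken on the right side of its vertical oval and on the upper side
of its horizontal one. The only basepoints within the main lattice lie in the
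squares of $B$. So for fixed even $s,t$, all weights are independent of $w$.
Choose $s,t$ so that all $\mu_X$ vanish. We obtain a copy of $\Gamma(x,B)$ in some
$\widetilde S(D,\kk)$. This set is convex, so it is enough to show that no
covering relation in it joins the copy to its complement.

Each point of the generator lies between the two basepoints of its column, and
between those of its row. So every bigon at this point contains a basepoint. The
rectangle spanned by two points also contains a basepoint, unless both are main
points:
\begin{itemize}
\item for two diagonal corners, it contains the upper one;
\item for $z_c$ and $z_{c'}$ with $c<c'$, it contains $(c+1,y_c)$;
\item for a diagonal corner and $z_c$, it contains $(1,y_{M+1})$ or
$(2,y_{M+2})$;
\item for a main point and a diagonal corner, it contains the lower end of the
vertical main segment or the corner just to its right;
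\item for a main point and $z_c$, it contains the right end of the horizontal
main segment or the corner just above it.
\end{itemize}
A rectangle between two main points which contains no basepoint avoids $B$. So it
leads to another element of $\Gamma(x,B)$.
\end{proof}

\subsection{Proof of Theorem \ref{univ}}
Take $\Gamma$ from Lemma \ref{rank}, and $D$, $\kk$ from Lemma \ref{knot}. Then
$|\Gamma|$ is a wedge summand of $|\widetilde S(D,\kk)|$. By
Lemma \ref{interval}, applied to the interval above its minimum, $|\Gamma|$ is a
shift of
$$\Delta(\Gamma)/\Delta(\Gamma\setminus\{x\})\simeq
\Sigma\,\Delta(\Gamma\setminus\{x\}).$$
So it is a shift of the suspension spectrum of $Y$.

The spectrum $|\widetilde S(D,\kk)|$ is the total cofibre of the cube of
subspectra $\E(D,\kk-\epsilon)$, $\epsilon\in\{0,1\}^n$. By Theorem \ref{main},
this cube is equivalent, up to a shift, to the cube $\F_{k-|\epsilon|}$ for some
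$k$. Represent $\F$ by a sequence of inclusions, and take quotients in the first
direction. We obtain an $(n-1)$--cube of spectra $\F_i/\F_{i-1}$ in which all
maps are constant. Its total cofibre is
$$\bigvee_{J\subset\{2,\dots,n\}}\Sigma^{|J|}\,\hF_{k-|J|}(K).$$
This proves the first statement. Every nonzero Steenrod operation is nonzero on
some finite complex, which gives the second. For the last one take
$Y=\mathbb{CP}^2$, and note that $\operatorname{Sq}^2$ vanishes on wedges of Moore
spectra.
\qed

\end{document}
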